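# Quasi-isometric rigidity of metabelian groups over function fields in several variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a field of characteristic $p>0$, let $Q\le K^*$ be finitely generated, and let $A\neq0$ be a finitely generated torsion-free $\mathbb F_p[Q]$-module. Suppose that $\Gamma=A\rtimes Q$ is infinite and finitely presented. If $\mathbb F_p(Q)$ has transcendence degree at least two, then every finitely generated group quasi-isometric to $\Gamma$ is virtually isomorphic to $\Gamma$. In transcendence degree one this always fails. For the groups of the first kind, we thereby solve two problems of Farb and Mosher: we classify them up to quasi-isometry, and we show that quasi-isometries preserve their Bieri–Strebel invariant.

---

For some years it seemed possible that solubility could be read off the large scale geometry of a group. Gromov had shown this for virtual nilpotence. Farb and Mosher then proved that the soluble Baumslag–Solitar groups are determined by their geometry up to finite groups [13]. The general hope ended with the wreath products of Dyubina [9], which are quasi-isometric to metabelian groups without being virtually soluble.

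Those examples are not finitely presented. Having dealt with the finitely presented non-polycyclic abelian-by-cyclic groups [14], Farb and Mosher proposed the finitely presented metabelian groups as the next case [15]. They asked for a classification up to quasi-isometry, and they asked whether the invariant $\Sigma_A$ of Bieri and Strebel [5] is geometric.

Call a finitely generated group $\Gamma$ *quasi-isometrically rigid* if every finitely generated group quasi-isometric to $\Gamma$ has a finite index subgroup that maps with finite kernel onto a finite index subgroup of $\Gamma$. The later results closest to ours are the following.

- **Polycyclic groups.** Eskin, Fisher and Whyte [11, 12] and Peng [22] described the quasi-isometries of large families. A recent preprint [21] proves that being virtually polycyclic is a geometric property.
- **Groups of infinite rank.**
  - *Lamplighters.* Their quasi-isometries are described in [11, 12] over $\mathbb Z$, and by Genevois and Tessera [17] over one-ended finitely presented groups.
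  - *Function fields in one variable.* Bux [6] studied soluble arithmetic groups through their action on a level set of a sum of height functions in a product of buildings. In rank one the buildings are trees. These level sets were studied further in [3], and their quasi-isometries in [8].

We pass to function fields in any number of variables. Let $K$ be a field of characteristic $p>0$, let $Q\le K^*$ be finitely generated, and let $A\ne0$ be a finitely generated torsion-free module over the subring $\mathbb F_p[Q]$ of $K$. Let $d$ be the transcendence degree of $\mathbb F_p(Q)$.

**Theorem A.** *Suppose that $\Gamma=A\rtimes Q$ is infinite and finitely presented. Then $\Gamma$ is quasi-isometrically rigid if and only if $d\ge2$.*

One rigid example is
$$\mathbb F_p\Bigl[x,y,\frac1{xy(1-x)(1-y)}\Bigr]\rtimes\langle x,\,y,\,1-x,\,1-y\rangle .$$
We know of no earlier quasi-isometrically rigid soluble group of infinite rank.

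**Corollary B.** *Let $\Gamma=A\rtimes Q$ be finitely presented with $d\geq2$. Let $\Gamma'=A'\rtimes Q'$ be a group of the same form, for any prime $p'$ and any transcendence degree. The two groups are quasi-isometric if and only if there are finite index subgroups $Q_0\le Q$ and $Q_0'\le Q'$, finite index submodules $A_0\le A$ and $A_0'\le A'$ over them, and compatible isomorphisms $Q_0\cong Q_0'$ and $A_0\cong A_0'$. In that case $p=p'$, and a linear isomorphism of the character spaces carries $\Sigma_A$ to $\Sigma_{A'}$.*

We do not solve the problems of Farb and Mosher for all metabelian groups. Characteristic zero, non-split extensions and modules with several associated primes are not treated.

Section 3 uses the level sets of [6], and our general setting resembles that of [6], which has a precursor in Åberg's work [1]. Valuations define heights on the group, the product formula ties these heights together, and tameness controls how the flat sheets of the group fit together. In one variable, a sheet may choose its end in each tree independently. In several variables, we show that all the ends must come from a single global vector. Hence a typical quasi-isometry permutes the cosets of $Q$. The Frobenius map makes this permutation additive, and tameness makes it a commensuration.

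Several other ideas are borrowed. Invariant measures on spaces of quasi-isometries come from Shalom [24], and the use of the resulting drift from Austin [2]. The parallelogram argument is in the spirit of Schwartz [23]. Frobenius powers of a relation were exploited in dynamics by Ledrappier [20] and by Kitchens and Schmidt [19]. The final reconstruction of the group is Furman's [16].

Sections 1 and 2 fix notation. Section 3 treats $d=1$. Sections 4 to 7 prove Theorem 2.1, which describes almost every quasi-isometry of $\Gamma$. Section 8 deduces Theorem A and Corollary B.

## 1. Preliminaries on valuations and tameness

Rigidity depends only on the commensurability class. So we assume that $Q$ is free abelian with basis $t_1,\dots,t_n$, where $n\geq1$, and that $K=\mathbb F_p(Q)$. Then $d\geq1$. Throughout,

- $t^q:=t_1^{q_1}\cdots t_n^{q_n}$ for $q\in\mathbb Z^n$, and $|q|$ is the maximum norm;
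- $R:=\mathbb F_p[Q]$, and $\bar R$ is its normalization, a finitely generated $R$-module;
- $r$ is the rank of $A$, and we fix an embedding $A\subseteq\bar R^r$;
- $\chi_v(q):=v(t^q)$ for a real valuation $v$ of $K$, regarded as a linear form on $\mathbb R^n$;
- $\Delta$ is the set of all forms $\chi_v$, including $0$.

The invariant $\Sigma_A$ consists of the rays outside $\Delta$.

**Citation 1.1** (Bieri–Strebel [5], Bieri–Groves [4]).

1. *The set $\Delta$ is a finite union of closed rational polyhedral cones of dimension $d$.*
2. *A form $\chi$ lies outside $\Delta$ if and only if there is a relation $1=\sum_u c_ut^u$ with $c_u\in\mathbb F_p$ and $\chi(u)>0$ for all $u$ that occur.*
3. *The group $\Gamma$ is finitely presented if and only if $\Delta\cap-\Delta=\{0\}$.*

We fix a decomposition as in (1) and speak of *the cones* of $\Delta$. The next lemma is our only use of finite presentability.

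**Lemma 1.2.** *The set $\Delta$ spans $(\mathbb R^n)^*$. If $\Gamma$ is finitely presented, the linear spans of the cones of $\Delta$ have intersection $\{0\}$.*

*Proof.* The span of $\Delta$ is rational. If $\Delta$ annihilates $u\in\mathbb Z^n$, then all valuations vanish on $t^u$. So $t^u$ is algebraic over $\mathbb F_p$, hence a root of unity, and $u=0$.

Let $W$ be the intersection of the spans. It is a rational subspace, say of dimension $w$. Let $Q_0\le Q$ be its annihilator. Valuations extend from $\mathbb F_p(Q_0)$ to $K$, so the analogue of $\Delta$ for $Q_0$ is the image of $\Delta$ modulo $W$. This image has dimension $d-w$. By Citation 1.1, the field $\mathbb F_p(Q_0)$ has transcendence degree $d-w$. Hence a basis of a complement of $Q_0$ in $Q$ is algebraically independent over that field. Any valuation of $\mathbb F_p(Q_0)$ therefore extends with arbitrary values on this basis. Thus $W\subseteq\Delta$, and $W=0$ by Citation 1.1(3). ∎

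A valuation is *divisorial* if it is the order along a prime divisor on a normal variety with function field $K$.

**Lemma 1.3.** *Every non-zero rational $\chi\in\Delta$ is a positive multiple of $\chi_v$ for a divisorial $v$.*

*Proof.* Choose $u$ on which $\chi$ takes its least positive value. Since $\chi\in\Delta$, the element $t^u$ is not a unit in the finitely generated ring $\mathbb F_p[t^q:\chi(q)\ge0]$. So it lies in a height one prime of the normalization. The associated valuation vanishes on $t^q$ for $q\in\ker\chi$ and is positive on $t^u$. ∎

We also need a projective model.

- $X$ is the normalization of the closure of $\operatorname{Spec}R$ in $(\mathbb P^1)^n$.
- $D$ is the pullback to $X$ of $\sum_i(\{t_i=0\}+\{t_i=\infty\})$. It is ample, and its complement is $\operatorname{Spec}\bar R$.
- $U_\omega$, for $\omega\in\{\pm1\}^n$, is the preimage of the affine chart with coordinates $t_i^{\omega_i}$. These sets form an affine cover of $X$, and $D$ has equation $t^\omega$ on $U_\omega$.
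- $\|f\|$, the *size* of $f\in\bar R^r$, is the least $m\ge0$ such that all coordinates of $f$ lie in $H^0(X,\mathcal O(mD))$.
- $v(f)$ is the minimum of $v$ over the coordinates of $f$.

We have $\|f+g\|\le\max(\|f\|,\|g\|)$ and $\|t^qf\|\le\|f\|+|q|$. Since $\dim X=d$, there is a constant $C$ with
$$\#\{f:\|f\|\le m\}\le\exp(Cm^d)\qquad\text{for }m\ge1. \tag{1}$$

One should think of $f$ as located near $q$ when $\|t^{-q}f\|$ is small. The product formula implies that a non-zero vector cannot be located near two distant points.

**Lemma 1.4.** *For each divisorial $v$ there is $C_v$ such that $|v(f)|\le C_v\|f\|$ for all non-zero $f\in\bar R^r$. Moreover, there is $\gamma>0$ such that*
$$\|f\|+\|t^{-q}f\|\ge\gamma|q|\qquad\text{for all }f\ne0\text{ and }q\in\mathbb Z^n. \tag{2}$$

*Proof.* For the first claim we may assume $r=1$. Choose a normal projective model over $X$ on which $v$ is a prime divisor. Let $D'$ be the pullback of $D$, and take degrees with respect to a projective embedding. Principal divisors have degree zero, so the effective divisor $\operatorname{div}(f)+\|f\|D'$ has degree $\|f\|\deg D'$. Each of its coefficients lies between $0$ and this number. The bound follows.

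By Lemmas 1.2 and 1.3, finitely many divisorial $v$ have forms $\chi_v$ that span $(\mathbb R^n)^*$. For each of them, $|\chi_v(q)|\le|v(f)|+|v(t^{-q}f)|$. This gives (2). ∎

**Observation 1.5.** *After enlarging $A$ by finite index, we may assume that every $f\in\bar R^r$ with finite $Q$-orbit modulo $A$ lies in $A$.*

Indeed, these vectors form a submodule $\tilde A$ of the noetherian module $\bar R^r$. The quotient $\tilde A/A$ is spanned over $\mathbb F_p$ by finitely many finite orbits, so it is finite. Hence $\tilde A$ has the required property. We replace $A$ by $\tilde A$.

## 2. Sheets and the space of quasi-isometries

We write elements of $\Gamma$ as pairs $(a,q)$, with $(a,q)(b,q')=(a+t^qb,q+q')$. The coordinate $q$ is the *height*. Fix a finite set $\mathcal S$ of non-zero module generators of $A$. We use the left invariant word metric given by $\mathcal S$ and the basis of $\mathbb Z^n$.

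The cosets
$$\mathbf S_a:=\{(a,q):q\in\mathbb Z^n\},\qquad a\in A,$$
are the *sheets* of $\Gamma$. Left translation permutes them by the affine action of $\Gamma$ on $A$. Thus $\Gamma\le\operatorname{Sym}(A)$. Let $\mathcal C$ be the commensurator of $\Gamma$ in $\operatorname{Sym}(A)$.

Given $a\in A$, every finite index subgroup of $\Gamma$ contains an element whose only fixed point is $a$. So such a subgroup has trivial centralizer in $\operatorname{Sym}(A)$. Since $\Gamma$ is finitely generated, it follows that $\mathcal C$ is countable.

Let $\Lambda$ be a finitely generated group and let $\kappa\geq1$. A *$\kappa$-correspondence* is a subset $\Phi\subseteq\Lambda\times\Gamma$ that projects onto both factors and satisfies
$$\operatorname{dist}(y,y')\le\kappa\operatorname{dist}(x,x')+\kappa,\qquad \operatorname{dist}(x,x')\le\kappa\operatorname{dist}(y,y')+\kappa$$
for all $(x,y),(x',y')\in\Phi$. These subsets form a locally compact space $\mathcal X_\kappa(\Lambda,\Gamma)$ under pointwise convergence. The correspondences containing $(1,1)$ form a compact open subset. The group $\Lambda\times\Gamma$ acts by left translations, and each factor acts properly and cocompactly.

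For $\Lambda=\Gamma$, we say that $\Phi$ *matches* $a$ with $a'$ if, for some $C$, infinitely many pairs $(x,y)\in\Phi$ have $x$ within $C$ of $\mathbf S_a$ and $y$ within $C$ of $\mathbf S_{a'}$. This is a Borel condition, and it is compatible with the action of $\Gamma\times\Gamma$.

**Theorem 2.1.** *Let $\Gamma$ be finitely presented with $d\ge2$, and let $\mu$ be a $\Gamma\times\Gamma$-invariant Radon measure on $\mathcal X_\kappa(\Gamma,\Gamma)$. For $\mu$-almost every $\Phi$, the matching relation is the graph of a permutation $F_\Phi\in\mathcal C$.*

In the proof it is easier to work with maps. Assume $\mu\ne0$. Given $\Phi$, choose for each $x$ one of its finitely many partners $\varphi(x)$, uniformly and independently. This produces a $\Gamma\times\Gamma$-invariant measure on quasi-isometries $\varphi\colon\Gamma\to\Gamma$. The matching relation can be read off from $\varphi$.

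The set $\{\varphi(1)=1\}$ has finite positive measure and is a fundamental domain for the action on the target. By restricting and normalizing, we obtain a probability measure $\mathbb P$ that is invariant under the right action
$$\varphi\mapsto\varphi_g,\qquad\varphi_g(x):=\varphi(g)^{-1}\varphi(gx).$$
It suffices to prove the conclusion $\mathbb P$-almost surely. We argue on ergodic components, so we assume that $\mathbb P$ is ergodic. We write
$$\varphi(a,q)=\bigl(\alpha(a,q),\psi(a,q)\bigr)\qquad\text{and}\qquad\varphi_a:=\varphi_{(a,0)}.$$

**Observation 2.2.** *If $x$ and $x'$ are at bounded distance, then $|\psi(x')-\psi(x)|$ and $\|t^{-\psi(x)}(\alpha(x')-\alpha(x))\|$ are bounded, independently of $\varphi$.* ∎

## 3. Example: curves and trees

The case $d=1$ shows what has to be overcome. Here the geometry retains only the valences of finitely many trees and the height functions on them. For two trees, Heisenberg groups were used in a similar way in [7].

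**Proposition 3.1.** *If $d=1$, then $\Gamma$ is not quasi-isometrically rigid.*

*Proof.* Let $S$ be the support of $D$. Then $\bar R$ is the ring of $S$-integers of the global field $K$, a cocompact lattice in $\prod_{v\in S}K_v$. The module $A$ has finite index in $\bar R^r$. Let $\mathfrak m_v$ be the maximal ideal at $v$ and $k_v$ the residue field. Let $H$ be the Heisenberg group scheme. We consider two sets of data:

- $N=A$ and $N_v=K_v^r$, filtered by $N_v^j=(\mathfrak m_v^{4j})^r$, with $q\in\mathbb Z^n$ acting by $t^{4q}$;
- $N=H(\bar R)^r$ and $N_v=H(K_v)^r$, filtered by $N_v^j=(\mathfrak m_v^j\times\mathfrak m_v^j\times\mathfrak m_v^{2j})^r$, with $q$ acting by $(t^q,t^q,t^{2q})$.

In both cases $N$ is a cocompact lattice in $\prod_vN_v$, and $N\rtimes\mathbb Z^n$ is finitely generated. The cosets of the groups $N_v^j$ are the vertices of a tree $T_v$ with height function $h_v=j$. Each vertex has one neighbour below it and $|k_v|^{4r}$ neighbours above it. So in both cases we obtain the same locally finite metric space
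$$\Bigl\{(q,(y_v))\in\mathbb Z^n\times\prod_{v\in S}T_v\ :\ h_v(y_v)=\chi_v(q)\text{ for all }v\Bigr\}.$$
The group $(\prod_vN_v)\rtimes\mathbb Z^n$ acts transitively on this space with compact open stabilizers. Hence $N\rtimes\mathbb Z^n$ acts properly with finitely many orbits, and the two versions of $N\rtimes\mathbb Z^n$ are quasi-isometric.

The first version has finite index in $\Gamma$. In every finite index subgroup of the second, infinitely many elements are commutators of torsion elements. Any homomorphism to $\Gamma$ kills them all, since torsion elements of $\Gamma$ commute. ∎

From now on, $\Gamma$ is finitely presented and $d\ge2$.

## 4. Higher dimensions: straightening a sheet

The hypothesis $d\ge2$ enters through the Enriques–Severi–Zariski lemma [18, III.7.8]: on a normal projective variety of dimension at least two, an ample divisor $D$ satisfies $H^1(X,\mathcal O(-mD))=0$ for all large $m$.

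**Proposition 4.1.** *Let $q\mapsto(\alpha(q),\psi(q))$ be a Lipschitz map $\mathbb Z^n\to\Gamma$. Suppose that $\psi(q)=Lq+o(|q|)$ for some $L\in\mathrm{GL}_n(\mathbb R)$. Then there is a unique $\beta\in\bar R^r$ with*
$$\bigl\|t^{-\psi(q)}(\beta-\alpha(q))\bigr\|=o(|q|).$$

*Proof.* Uniqueness follows from (2).

Choose an integer $c\ge3$ with the following two properties. First, along each edge of $\mathbb Z^n$ starting at $q$, the function $\alpha$ changes by $t^{\psi(q)}f$ with $\|f\|\le c$. Second, there are lattice points $P(x)$ for $x\in\mathbb R^n$, with $P(0)=0$ and $|LP(x)-x|\le c$, such that any $P(x)$ and $P(y)$ are joined by an edge path whose image under $L$ stays within $c$ of the segment $[x,y]$. We use only these paths. Put $\mathcal I_m:=\mathcal O(-mD)^r$. Fix $m_0\ge2c$ such that $H^1(X,\mathcal I_m)=0$ for $m\ge m_0$.

*Construction at one base point.* After a left translation, assume that $\alpha(0)=0$ and $\psi(0)=0$. Let $m_1\ge m_0$ be such that, for all $m\ge m_1$,
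$$|\psi(q)-Lq|\le m\quad\text{whenever}\quad|Lq|\le4m. \tag{3}$$
For $m\ge m_1$ and $\omega\in\{\pm1\}^n$, put $\alpha_{\omega,m}:=\alpha(P(3m\omega))$.

Consider the path from $P(3m\omega)$ to $P(3m\omega')$. If $\omega_i=\omega'_i$, then $\omega_i\psi_i\ge2m-c\ge m+c$ along this path. If $\omega_i\neq\omega'_i$, then $t_i$ is a unit on $U_\omega\cap U_{\omega'}$. Summing the increments of $\alpha$, we find
$$\alpha_{\omega,m}-\alpha_{\omega',m}\in\mathcal I_m(U_\omega\cap U_{\omega'}).$$
These differences form a Čech cocycle for an affine cover, and it is a coboundary by the choice of $m_0$. Thus there is a single $\beta_m\in\bar R^r$ with
$$\alpha_{\omega,m}-\beta_m\in\mathcal I_m(U_\omega)\qquad\text{for all }\omega. \tag{4}$$

The path from $P(3m\omega)$ to $P(3(m+1)\omega)$ shows in the same way that $\alpha_{\omega,m+1}-\alpha_{\omega,m}\in\mathcal I_m(U_\omega)$. Hence $\beta_{m+1}-\beta_m$ is a global section of $\mathcal I_m$, and so it vanishes. Call the common value $\beta$.

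Along the path from $0$ to $P(3m_1\omega)$ we have $|\psi|\le5m_1$. Therefore $\|\alpha_{\omega,m_1}\|\le6m_1$. Applying (4) on each chart gives $\|\beta\|\le6m_1$.

*Moving the base point.* We can centre this construction at any $q_0\in\mathbb Z^n$. This gives a vector $\beta(q_0)$ with
$$\bigl\|t^{-\psi(q_0)}(\beta(q_0)-\alpha(q_0))\bigr\|\le6m_1(q_0).$$
For every $\eta>0$ there is $C_\eta$ such that
$$|\psi(q_0+q)-\psi(q_0)-Lq|\le\eta(2|q_0|+|q|)+C_\eta .$$
So we can satisfy (3) with $m_1(q_0)=o(|q_0|)$.

It remains to see that $\beta(q_0)=\beta(0)$. Fix $q_0$ and let $m$ tend to infinity. The difference $\alpha(q_0+P(3m\omega))-\alpha(P(3m\omega))$ is a sum of boundedly many increments at heights $3m\omega+o(m)$. Together with (4) at both base points, this shows that $\beta(q_0)-\beta(0)\in\mathcal I_1(U_\omega)$ for every $\omega$. Hence the difference is zero. ∎

## 5. The drift of the heights

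We now verify the hypothesis of Proposition 4.1 on all sheets of a typical quasi-isometry.

**Lemma 5.1.** *There is a linear map $L\colon\mathbb R^n\to\mathbb R^n$ such that, almost surely, $\psi(a,q)=Lq+o(|q|)$ for each $a\in A$.*

*Proof.* The function $(q,\varphi)\mapsto\psi(0,q)$ is a cocycle for $\mathbb Z^n$, bounded for each $q$. By Birkhoff's theorem, the limit $L_\varphi u:=\lim_k\psi(0,ku)/k$ exists for each $u\in\mathbb Z^n$. Parallel lines stay at bounded distance, so this limit is $\mathbb Z^n$-invariant. It is therefore the conditional expectation of $\psi(0,u)$ on the $\mathbb Z^n$-invariant sets, and hence additive in $u$. Since $\psi$ is Lipschitz and rational directions are dense, we get $\psi(0,q)=L_\varphi q+o(|q|)$.

By ergodicity, it remains to prove that $L_\varphi$ is $A$-invariant. Fix $u\in\mathbb Z^n$ and $s\in A$, and put $s_k:=t^{ku}s$. Let $\tau\in L^2(\mathbb P)$ be a coordinate of $L_\varphi u$, and let $\pi$ be the representation of $\Gamma$ on $L^2(\mathbb P)$.

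Form the alternating sum of $\psi(a,ku)-\psi(a,0)$ over the parallelogram $a=0,\ s,\ s+s_k,\ s_k$. Adding $s$ is a bounded move at height $0$, and adding $s_k$ is a bounded move at height $ku$. So the alternating sum is bounded. The error $\psi(a,ku)-\psi(a,0)-kL_{\varphi_a}u$ has the same distribution for all $a$, and it is $o(k)$ in $L^2$. Dividing by $k$, we obtain
$$(1-\pi(s))(1-\pi(s_k))\tau\longrightarrow0 .$$

Let $\Pi_k$ be the projection onto the orthogonal complement of the vectors fixed by $s_k$. These projections commute. Since $ps_k=0$, the last limit implies $\Pi_0\Pi_k\tau\to0$. Since $\tau$ is $\mathbb Z^n$-invariant,
$$\langle\Pi_j\tau,\Pi_k\tau\rangle=\|\Pi_0\Pi_{k-j}\tau\|^2\qquad\text{and}\qquad\langle\Pi_k\tau,\tau\rangle=\|\Pi_0\tau\|^2 .$$
By the first identity, the Cesàro means of the vectors $\Pi_k\tau$ tend to zero in norm. By the second, $\Pi_0\tau=0$. So $s$ fixes $\tau$. ∎

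**Lemma 5.2.** *The map $L$ is invertible.*

*Proof.* Suppose that $Lu=0$ for some $u\in\mathbb R^n$ with $|u|=1$. Let $0<\delta<1$, and let $\rho$ be large depending on $\delta$. The constants $c_0,C_1,C_2,C_3$ below depend on neither $\delta$ nor $\rho$.

By Lemma 1.2, some cone $\sigma$ of $\Delta$ does not annihilate $u$. Let $\nu\colon\mathbb Z^n\to\mathbb Z^d$ be the quotient by the annihilator of $\sigma$. Its linear extension does not kill $u$. A generic form in $\sigma$ comes from a valuation and separates the fibres of $\nu$. Therefore monomials with distinct images under $\nu$ are linearly independent over $\mathbb F_p$.

The lattice points within $\delta\rho$ of the segment $[0,\rho u]$ have at least $c_0\delta^{d-1}\rho^d$ distinct images under $\nu$. Let $I$ contain one such point for each image. Fix $s\in\mathcal S$. The vectors $t^qs$, for $q\in I$, are then a basis of a subgroup $B\cong\mathbb F_p^I$ of $A$.

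Let $b\in B$ and $q\in I$, and put $b':=b+t^qs$. Join $(b,0)$ to $(b',0)$ as follows: go straight along $\mathbf S_b$ to height $q$, cross to $\mathbf S_{b'}$, and come straight back. By Lemma 5.1 and invariance of $\mathbb P$, with probability at least $3/4$ both $a=b$ and $a=b'$ satisfy
$$|\psi(a,q')-\psi(a,0)-Lq'|\le\delta\rho\qquad\text{for all }|q'|\le3\rho .$$
Since $Lu=0$, the function $\psi$ then stays within $C_1\delta\rho$ of $\psi(b,0)$ along the whole path.

Tile $\mathbb Z^n$ by cubes of side $\ell=\lceil C_2\delta\rho\rceil$, shifted uniformly at random and independently of $\varphi$. If $C_2$ is large, then with probability at least $1/2$ all values of $\psi$ on the path lie in one cube.

Call two points $(\alpha,\psi)$ and $(\alpha',\psi')$ of $\Gamma$ *equivalent* if $\psi$ and $\psi'$ lie in the same cube, say with lowest corner $z$, and $\|t^{-z}(\alpha-\alpha')\|\le2\ell$. This is an equivalence relation. By Observation 2.2, if $\psi$ stays in one cube along the path, then $\varphi(b,0)$ and $\varphi(b',0)$ are equivalent.

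Pull the relation back to $B$ by $b\mapsto\varphi(b,0)$. The fibres of $\varphi$ have bounded size, so by (1) each class has at most $\exp(C_3\delta^d\rho^d)$ elements. By averaging, for some $\varphi$ and some shift there is a class $Y\subseteq B$ such that $b+t^qs\in Y$ for at least half of the pairs $(b,q)\in Y\times I$.

Let $\mathbf b=(\mathbf b_q)_{q\in I}$ be uniformly distributed on $Y$. The chain rule for entropy gives
$$\log|Y|\ \ge\ \sum_{q\in I}H\bigl(\mathbf b_q\mid\mathbf b_{q'},\ q'\ne q\bigr)\ \ge\ \tfrac12|I|\log2 .$$
Hence $C_3\delta^d\ge\frac12c_0\delta^{d-1}\log2$. This is false for small $\delta$. ∎

By Proposition 4.1, almost every $\varphi$ assigns to each sheet $\mathbf S_a$ a vector $F_\varphi(a)\in\bar R^r$. We often write $F$ for $F_\varphi$. The uniqueness in that proposition shows that $F_\varphi(a)$ is measurable in $\varphi$ and that
$$F_{\varphi_g}=\varphi(g)^{-1}\circ F_\varphi\circ g. \tag{5}$$
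Put $e(\varphi):=F_\varphi(0)$. Then (5) gives
$$F(a)=\alpha(a,q)+t^{\psi(a,q)}\,e(\varphi_{(a,q)}). \tag{6}$$
In particular, $\|e(\varphi_{(a,q)})\|=o(|q|)$ for each $a$.

**Proposition 5.3.** *Almost surely, $F$ is a permutation of $A$, and its graph is the matching relation.*

*Proof.* The function $e$ takes countably many values. By Poincaré recurrence, each coordinate axis of $\mathbb Z^n$ almost surely contains infinitely many $q$ with $e(\varphi_{(0,q)})=e(\varphi)$. For such $q$, equation (6) reads
$$(1-t^{\psi(0,q)})F(0)=\alpha(0,q)\in A .$$
Since $L$ is invertible, these vectors $\psi(0,q)$ generate a finite index subgroup of $\mathbb Z^n$. So $F(0)\in A$ by Observation 1.5. By (6) again, the corresponding points $\varphi(0,q)$ lie at bounded distance from $\mathbf S_{F(0)}$. Thus $0$ is matched with $F(0)$. By invariance, every $a$ is matched with $F(a)\in A$.

Conversely, suppose that $a$ is matched with $a'$. Then $\|t^{-\psi(a,q)}(F(a)-a')\|=o(|q|)$ along an infinite sequence of points $q$. So $a'=F(a)$ by (2).

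We have shown, for every invariant Radon measure, that the matching relation is almost everywhere the graph of a map $A\to A$. Applying this also to the image of $\mu$ under $\Phi\mapsto\Phi^{-1}$ proves that the map is bijective. ∎

## 6. The Frobenius map and additivity

**Proposition 6.1.** *Almost surely, the map $E(a):=F(a)-F(0)$ is additive.*

*Proof.* Fix $s\in A$. Put
$$J(a):=F(a+s)-F(a)\qquad\text{and}\qquad\lambda(b):=\mathbb P\bigl(J(b)\ne J(0)\bigr).$$
We must show that $\lambda=0$. By (5), we have $\mathbb P(J(a+b)\ne J(a))=\lambda(b)$ for all $a$. So $\lambda$ is subadditive.

We claim that $\lambda(t^qb)\to0$ as $|q|\to\infty$, for each fixed $b$. By (5), for each fixed $f\in A$ the distribution of
$$t^{-\psi(a,q')}\bigl(F(a+t^{q'}f)-F(a)\bigr) \tag{7}$$
is independent of $a$ and $q'$. Hence its size is bounded in probability. Put $b':=t^qb$ and
$$Z:=J(b')-J(0)=\bigl(F(s+b')-F(s)\bigr)-\bigl(F(b')-F(0)\bigr).$$

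The following estimates hold in probability as $|q|\to\infty$. The sheets $\mathbf S_0$ and $\mathbf S_{b'}$ are at bounded distance at height $q$, and both have drift $L$. So $\psi(b',0)=o(|q|)$. The first expression for $Z$, together with (7) for $f=s$ and $q'=0$, now gives $\|Z\|=o(|q|)$.

Next, both $\psi(s,q)$ and $\psi(0,q)$ equal $Lq+o(|q|)$. The second expression for $Z$, together with (7) for $f=b$ and $q'=q$, gives $\|t^{-\psi(0,q)}Z\|=o(|q|)$. Since $L$ is invertible, (2) implies that $\mathbb P(Z\ne0)\to0$. This proves the claim.

By Citation 1.1, the set $\Delta$ is a proper subset of $(\mathbb R^n)^*$, so there is a relation $1=\sum_uc_ut^u$ in which all $u$ are non-zero. Its $p^k$-th power is $1=\sum_uc_ut^{p^ku}$. Therefore
$$\lambda(b)\le\sum_u\lambda\bigl(t^{p^ku}c_ub\bigr).$$
The number of terms does not depend on $k$, and each term tends to zero. ∎

Call an additive map $E\colon A\to A$ *local* if
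$$\bigl\|t^{-\lfloor Lq\rfloor}E(t^qs)\bigr\|=o(|q|)\qquad\text{for all }s\in\mathcal S,$$
where integer parts are taken coordinatewise. This condition involves infinitely many sheets at once, and our estimates are not uniform over sheets. However, additivity allows us to choose the sheets on which we compute.

**Lemma 6.2.** *Almost surely, the map $E$ of Proposition 6.1 is local.*

*Proof.* Fix $\varepsilon>0$. Let $G_\rho$ be the event that, for all $q$,
$$|\psi(0,q)-Lq|\le\varepsilon|q|+\rho\qquad\text{and}\qquad\|e(\varphi_{(0,q)})\|\le\varepsilon|q|+\rho .$$
Then $\mathbb P(G_\rho)\to1$ as $\rho\to\infty$. Call $a\in A$ *good* if $\varphi_a\in G_\rho$.

Exhaust $A$ by finite subgroups $B_1\le B_2\le\cdots$. The proportions of elements of $B_j$ that are not good form a reverse martingale. By Doob's maximal inequality, the probability that one of these proportions exceeds $1/4$ is at most $4(1-\mathbb P(G_\rho))$. So almost surely there is a $\rho$ for which none exceeds $1/4$. Fix such $\varphi$ and $\rho$. The constants $O(1)$ below may depend on them, but not on $q$.

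Given $s\in\mathcal S$ and $q$, we can now choose $a$ such that $a$, $a+s$ and $a+t^qs$ are all good. We have $E(s)=F(a+s)-F(a)$ and $E(t^qs)=F(a+t^qs)-F(a)$. By (6) and Observation 2.2,
$$\|t^{-\psi(a,0)}E(s)\|=O(1)\qquad\text{and}\qquad\|t^{-\psi(a,q)}E(t^qs)\|\le\varepsilon|q|+O(1).$$
Since $F$ is injective, $E(s)\ne0$. So the first estimate and (2) give $\psi(a,0)=O(1)$. As $a$ is good, it follows that $|\psi(a,q)-Lq|\le\varepsilon|q|+O(1)$. Hence
$$\|t^{-\lfloor Lq\rfloor}E(t^qs)\|\le2\varepsilon|q|+O(1).$$
Now let $\varepsilon$ run through a sequence tending to zero. ∎

## 7. Tameness, uniqueness, and commensurations

In this section, $|\cdot|_2$ denotes the Euclidean norm.

**Lemma 7.1.** *There are $\theta>0$ and finitely many pairs, each consisting of a divisorial valuation $v$ and a relation $1=\sum_uc_ut^u$, with the following property. For every $q\ne0$ there is a pair in which each $u$ satisfies*
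$$\langle q,u\rangle\le-\theta|q|_2\qquad\text{or}\qquad\chi_v(Lu)\ge\theta .$$

*Proof.* Let $x$ be a unit vector, and put $\chi:=-\langle x,\cdot\rangle$. Suppose that $\chi+L^*\Delta\subseteq\Delta$. Then, for every cone $\sigma$ of $\Delta$, the cone $\mathbb R_{>0}\chi+L^*\sigma$ lies in $\Delta$ and so has dimension at most $d$. Since $L^*\sigma$ already has dimension $d$, the form $(L^*)^{-1}\chi$ lies in the span of every $\sigma$. This contradicts Lemma 1.2.

So $\chi+L^*\chi'\notin\Delta$ for some $\chi'\in\Delta$. As $\Delta$ is closed, we may take $\chi'$ rational and non-zero. By Lemma 1.3, it is a positive multiple of some divisorial $\chi_v$. Citation 1.1(2) provides a relation in which each $u$ satisfies $\langle x,u\rangle<0$ or $\chi_v(Lu)>0$. This condition is open in $x$, and the unit sphere is compact. ∎

**Proposition 7.2.** *There are only countably many local maps $A\to A$.*

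*Proof.* We shall find $\varepsilon>0$ and $\rho_0$ with the following property. Let $\rho\ge\rho_0$, let $s\in\mathcal S$, and let $E$ be an additive map with
$$E(t^qs)=0\ \text{ for }|q|_2<\rho,\qquad\|t^{-\lfloor Lq\rfloor}E(t^qs)\|\le\varepsilon|q|_2\ \text{ for }|q|_2\ge\rho. \tag{8}$$
Then $E(t^qs)=0$ for all $q$.

This suffices. Every local map satisfies the second condition of (8), for all $s\in\mathcal S$, with some integer $\rho\geq\rho_0$. That condition passes to differences. So a local map is determined by $\rho$ and finitely many of its values.

Choose $\eta>0$ so small that the following holds for every $u$ occurring in Lemma 7.1, every $q\neq0$ and every $0<\tau\le\eta|q|_2$. We have $|q+\tau u|_2\le2|q|_2$, and if $\langle q,u\rangle\le-\theta|q|_2$, then $|q+\tau u|_2<|q|_2$. We require $\rho_0\ge1/\eta$.

Suppose that (8) holds, and let $q$ be a shortest vector with $E(t^qs)\ne0$. Then $|q|_2\ge\rho$. Let $\tau$ be a power of $p$ with $\eta|q|_2/p<\tau\le\eta|q|_2$. Take the pair that Lemma 7.1 provides for $q$, and raise its relation to the power $\tau$. This gives
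$$E(t^qs)=\sum_uc_u\,E(t^{q+\tau u}s).$$
The terms with $\langle q,u\rangle\le-\theta|q|_2$ vanish, by the choice of $q$. By (8) and Lemma 1.4, every non-zero term on the right therefore has valuation at least
$$\chi_v(Lq)+\theta\tau-C(\varepsilon|q|_2+1).$$
For the same reason, the left side has valuation at most
$$\chi_v(Lq)+C(\varepsilon|q|_2+1).$$
Here $C$ depends only on the finitely many valuations. It follows that
$$\theta\eta|q|_2/p\le2C(\varepsilon|q|_2+1).$$
This is impossible if $\varepsilon$ is small and $\rho_0$ is large. ∎

*Proof of Theorem 2.1.* By Proposition 6.1, Lemma 6.2 and Proposition 7.2, the permutation $F_\varphi$ almost surely lies in a fixed countable set. By (5), the distribution of the coset $\Gamma F_\varphi$ in $\Gamma\backslash\operatorname{Sym}(A)$ is invariant under right multiplication by $\Gamma$. It is an atomic probability measure, so each of its atoms has a finite orbit. Thus $\Gamma\cap F_\varphi^{-1}\Gamma F_\varphi$ almost surely has finite index in $\Gamma$. Applying this also to the inverse correspondences, we obtain $F_\Phi\in\mathcal C$ for almost every $\Phi$. ∎

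## 8. Groups quasi-isometric to $\Gamma$

The following argument adapts Furman's reconstruction method [16].

*Proof of Theorem A.* By Proposition 3.1, only the case $d\ge2$ remains. Let $\Lambda$ be a finitely generated group quasi-isometric to $\Gamma$. Choose $\kappa$ such that $\mathcal X:=\mathcal X_\kappa(\Lambda,\Gamma)$ is non-empty. Since $\Gamma$ is amenable, it preserves a probability measure on the compact space $\Lambda\backslash\mathcal X$. Summing over $\Lambda$ lifts this measure to a non-zero $\Lambda\times\Gamma$-invariant Radon measure $\mu$ on $\mathcal X$.

*Composing correspondences.* For $\Phi_1,\Phi_2\in\mathcal X$, the composite relation $\Phi_1\Phi_2^{-1}$ lies in $\mathcal X_{\kappa'}(\Gamma,\Gamma)$, where $\kappa'$ depends only on $\kappa$. It is unchanged by the diagonal action of $\Lambda$. Push forward the measure that $\mu\times\mu$ induces on $\Lambda\backslash\mathcal X^2$. The result is $\Gamma\times\Gamma$-invariant. It is a Radon measure: if $(1,1)\in\Phi_1\Phi_2^{-1}$, then after a diagonal translation both $\Phi_1$ and $\Phi_2$ contain $(1,1)$.

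Theorem 2.1 therefore defines, almost everywhere, an element
$$F(\Phi_1,\Phi_2):=F_{\Phi_1\Phi_2^{-1}}\in\mathcal C .$$
It is invariant under the diagonal action of $\Lambda$, and for $g_1,g_2\in\Gamma$ it satisfies
$$F(g_1\Phi_1,g_2\Phi_2)=g_1F(\Phi_1,\Phi_2)g_2^{-1},\qquad F(\Phi_2,\Phi_1)=F(\Phi_1,\Phi_2)^{-1}.$$

Consider the triple product $F(\Phi_1,\Phi_2)F(\Phi_2,\Phi_3)F(\Phi_3,\Phi_1)$. It is invariant under $\Lambda\times\Gamma\times\Gamma$, where $\Lambda$ acts diagonally and the two copies of $\Gamma$ act on $\Phi_2$ and $\Phi_3$. This action on $\mathcal X^3$ is proper and cocompact, so the quotient has finite measure. The action of $\Gamma$ on $\Phi_1$ conjugates the triple product. Its distribution is thus a finite measure on the countable group $\mathcal C$ that is invariant under conjugation by $\Gamma$. Each atom centralizes a finite index subgroup of $\Gamma$ and is therefore the identity. So the triple product is trivial almost everywhere.

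*The homomorphism.* By Fubini's theorem, we can fix $\Phi_0$ such that $\Theta(\Phi):=F(\Phi,\Phi_0)$ satisfies
$$F(\Phi_1,\Phi_2)=\Theta(\Phi_1)\Theta(\Phi_2)^{-1}\qquad\text{and}\qquad\Theta(g\Phi)=g\,\Theta(\Phi)$$
almost everywhere. Let $x\in\Lambda$. Diagonal invariance shows that $\Theta(x\Phi)^{-1}\Theta(\Phi)$ is essentially constant. Call its value $\iota(x)$. Then $\Theta(x\Phi)=\Theta(\Phi)\iota(x)^{-1}$, and $\iota\colon\Lambda\to\mathcal C$ is a homomorphism. After multiplying $\Theta$ on the right by a constant and conjugating $\iota$ accordingly, we may assume that $Y:=\Theta^{-1}(1)$ has positive measure.

*The kernel is finite.* The $\Gamma$-translates of $Y$ are disjoint, and $\Gamma$ acts cocompactly. So $\mu(Y)<\infty$. The kernel of $\iota$ preserves $Y$ and acts properly on $\mathcal X$. Hence it is finite.

*The image is commensurable with $\Gamma$.* The sets $\Theta^{-1}(g\,\iota(\Lambda))$, for $g\in\Gamma$, are $\Lambda$-invariant, and $\Gamma$ permutes them transitively. They all have the same positive measure in $\Lambda\backslash\mathcal X$. Distinct cosets give disjoint sets, so there are only finitely many such cosets. Thus $\Gamma\cap\iota(\Lambda)$ has finite index in $\Gamma$. The same argument, applied to the sets $\Theta^{-1}(\Gamma\iota(x))$ in $\Gamma\backslash\mathcal X$, shows that it has finite index in $\iota(\Lambda)$.

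So $\iota^{-1}(\Gamma)$ is a finite index subgroup of $\Lambda$ that maps with finite kernel onto a finite index subgroup of $\Gamma$. ∎

*Proof of Corollary B.* Compatible isomorphisms give $A_0\rtimes Q_0\cong A_0'\rtimes Q_0'$, so the condition is sufficient.

Conversely, let $\Gamma'$ be quasi-isometric to $\Gamma$. We may assume that $Q$ and $Q'$ are torsion-free. Then non-zero elements of $A'$ have infinite orbits, so finite index subgroups of $\Gamma'$ have no non-trivial finite normal subgroups. By Theorem A, the groups $\Gamma$ and $\Gamma'$ have isomorphic subgroups of finite index. The isomorphism identifies their torsion subgroups $A_0$ and $A_0'$, and also the quotients $Q_0$ and $Q_0'$. In particular, $p=p'$.

The ring $\mathbb F_p[Q_0]$ is the subring of $\operatorname{End}(A_0)$ generated by $Q_0$. So $Q_0\cong Q_0'$ extends to an isomorphism $\mathbb F_p(Q_0)\cong\mathbb F_p(Q_0')$. Valuations of these fields extend to $\mathbb F_p(Q)$ and $\mathbb F_p(Q')$. Hence the induced isomorphism of character spaces identifies the two sets $\Delta$, and therefore the two Bieri–Strebel invariants. ∎

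**Remark 8.1.** Theorem 2.1 concerns almost every quasi-isometry with respect to an invariant measure, which is all that Theorem A needs. We do not claim that every quasi-isometry of $\Gamma$ lies at bounded distance from a commensuration.
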